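\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\CP}{\mathbb C\mathbb P}
\newcommand{\RP}{\mathbb R\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\begin{document}
\title{Zoll Metrics, Small Divisors, and Closed Circles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bryant asked whether a surface must have constant Gauss curvature if all its curves of some fixed non-zero geodesic curvature are closed. We show that the answer is no, by constructing real-analytic, positively curved counterexamples on $S^2$. If the curves are also required to be simple and of equal length, however, we show that a metric on $S^2$ must be round. The same argument proves that a Zoll metric on $S^2$ is round if all its geodesics bisect the area.
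\end{abstract}

\bigskip

A {\em $k$-circle} on an oriented Riemannian surface is a maximal unit-speed curve of constant geodesic curvature $k$. On a round sphere, every $k$-circle is a simple closed curve. When $k=0$, this property is very far from characterizing the round metric. Zoll \cite{zoll} found surfaces of revolution whose geodesics are all simple, closed, and of equal length, and Guillemin \cite{guil}, confirming a prediction of Funk \cite{funk}, showed that the round metric has such a deformation in the direction of any odd function.

LeBrun and Mason \cite{lm1} traced this flexibility to the flexibility of totally real embeddings $\RP^2\hookrightarrow\CP_2$: the points of a Zoll surface are holomorphic disks with boundary on such an embedding. In \cite{lm2} they made the construction non-perturbative, by lifting the disks to the branched cover $\CP_1\times\CP_1$. Bohr and Paternain \cite{bopa} have since shown that disks in this cover, and in other ruled surfaces, also produce {\em Zoll magnetic systems}. These consist of a metric and a function such that all curves with that function as geodesic curvature are closed. Earlier examples on the torus are due to Asselle, Benedetti, and Berti \cite{ab1,abb}.

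All these constructions allow the prescribed curvature to vary from point to point. They therefore leave open the most direct analogue of Zoll's problem, which was posed by Bryant and recorded by Herreros \cite{her}: {\em if all the $k$-circles of a surface are closed, for one fixed $k\neq0$, must the Gauss curvature be constant?} The known results point toward an affirmative answer. Herreros proved rigidity under perturbations with small support. Asselle and Benedetti \cite{ab2} proved it when the Zoll property holds for a sequence $k\to\infty$; see also \cite{al}. Most recently, Junior and Miranda \cite{jm} proved that the round metric on $S^2$ is locally rigid for almost every $k$, and asked whether it is globally rigid for every $k\neq0$.

In this article, we show that both questions have a negative answer on $S^2$, even for real-analytic metrics; see Theorem \ref{main} below. We then show, in Theorem \ref{rigid}, that the answer on $S^2$ becomes affirmative if one retains the requirement of equal lengths from the definition of a Zoll metric.

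Our examples are surfaces of revolution. On such a surface the $1$-circles have a first integral of the form $x-R\sin\theta$, where $\theta$ is the direction of motion. This function extends meromorphically over each twistor disk, and carries the boundary of the disk onto the segment $[x-R,x+R]$. We take the endpoints of these segments as our unknowns; beyond this, no twistor theory is needed. The passage from one endpoint to the other defines a circle map, much as in John's study \cite{john} of the Dirichlet problem for the wave equation, and this brings in small divisors. The problem thus resembles that of standing water waves \cite{plto}. We fix the rotation number in advance, and choose it so badly approximable that the lower-order terms become a bounded perturbation. This device is borrowed from Bambusi and Paleari \cite{bapa}. We then apply Newton's method with an approximate inverse, in the manner of Zehnder \cite{zeh}.

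\bigskip

We begin by fixing notation. Let $\omega_0=\arccos(1/\sqrt7)$. Throughout, $\omega$ will be close to $\omega_0$, $t=\cos\omega$, and $\frac12\le\rho\le1$. The set
$$U_\rho=\{\cos\xi~:~|\Im m\,\xi|<\rho\}$$
is the interior of an ellipse, and so is convex. For a holomorphic function on $U_\rho$ or $U_\rho\times U_\rho$, let $|\cdot|_{\rho,s}$ denote the supremum of its derivatives of order at most $s$. The constants $C$, and those implied by $O(\cdot)$, will not depend on $\rho$, on $\omega$, or on the parameters $\epsilon$ and $M$ introduced later.

If $c=\cos\xi\in U_\rho$, the points $c_\pm=\cos(\xi\pm\omega)$ also lie in $U_\rho$. The polynomial
$$E(c,a)=(a-c_+)(a-c_-)=(c-ta)^2-(1-t^2)(1-a^2)$$
is symmetric in $c$ and $a$. Any symmetric holomorphic function of $c_+$ and $c_-$ is holomorphic in $c$. Its $c$-derivatives are bounded by its $\xi$-derivatives of the same or lower order, by the maximum principle, because $\sin\xi$ is bounded away from zero near $\partial U_\rho$.

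\begin{defn}
A {\em profile} is an odd holomorphic function $H$ on $U_\rho$, real on the real axis, such that $H(1)=1$ and $|H-\id|_{\rho,10}$ is less than a small absolute constant. Writing $H[a,b]=(H(a)-H(b))/(a-b)$, we associate with $H$ and $\omega$ the functions
\begin{align*}
x(c)&=\tfrac12\big(H(c_+)+H(c_-)\big),& d(c)&=H[c_+,c_-],\\
\Theta(c)&=(1-t^2)(1-c^2)\,d(c)^2,& W(c,a)&=H[c_+,a]\,H[c_-,a].
\end{align*}
\end{defn}

Since $\Theta=\frac14(H(c_+)-H(c_-))^2$, we have
\begin{equation}\label{factor}
(x-H(a))^2-\Theta=E\,W .
\end{equation}
The functions $d$ and $W$ are close to $1$, and $x'$ is close to $t$. We may therefore also view $\Theta$ as an even holomorphic function of $x$, which is positive on $(-x_0,x_0)$ and has simple zeros at $\pm x_0=\pm H(t)$. Derivatives with respect to $x$ will be denoted by subscripts. Now set
$$g_H=\frac{dx^2}{\Theta}+\Theta\,d\phi^2,\qquad \phi\in\RR/\Lambda\ZZ,\qquad \Lambda=\frac{4\pi}{|\Theta_x(x_0)|}.$$
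In terms of $\xi$ and $\psi=2\pi\phi/\Lambda$, this takes the form $A_1(c)\,d\xi^2+A_2(c)\sin^2\xi\,d\psi^2$, where the $A_i$ are holomorphic and agree at $c=\pm1$. If $g_0$ is the unit sphere metric, then $g_H=A_2g_0+(A_1-A_2)(1-c^2)^{-1}dc^2$. Thus $g_H$ is a real-analytic metric on $S^2$ which depends continuously on $H$ and $\omega$. Its Gauss curvature is $-\frac12\Theta_{xx}$. In particular, $g_{\id}$ is round, of curvature $\tan^2\omega$.

For $F$ holomorphic on $U_\rho\times U_\rho$ and $j\geq0$, we next define
$$T_jF(a)=\frac1{2\pi i}\oint F(c,a)\,E(c,a)^{-j-1/2}\,dc ,$$
where the contour encircles the segment joining the two roots of $E(\cdot,a)$, and $E^{1/2}\sim c$ at infinity. By testing on powers of $c-ta$, one finds that
\begin{equation}\label{mean}
T_jF(a)=\frac1{(2j)!}\int_{-1}^1(\partial_c^{2j}F)\Big(ta+\sigma\sqrt{(1-t^2)(1-a^2)},\,a\Big)\,dm_j(\sigma),
\end{equation}
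where $m_j$ is the probability measure proportional to $(1-\sigma^2)^{j-1/2}d\sigma$. Hence $T_j$ takes polynomials to polynomials, commutes with $(c,a)\mapsto(-c,-a)$, and satisfies $|T_jF|_{\rho,s}\le C|F|_{\rho,s+2j}$. Our goal will be to solve the equation
$$\Phi(H):=T_1\big[W^{-3/2}x'\big]=0 .$$
The function $\Phi(H)$ is even, and $\Phi(\id)=0$ for every $\omega$. For $s\le7$, the map $\Phi$ is analytic from the norm $|\cdot|_{\rho,s+3}$ to the norm $|\cdot|_{\rho,s}$, with uniform bounds on its derivatives of any given order.

\begin{lem}\label{closing}
If $H$ is a profile with $\Phi(H)=0$, then every $1$-circle of $g_H$ is a simple closed curve.
\end{lem}
\begin{proof}
Let $R=\sqrt\Theta$, and let $\theta$ be the angle from $\partial_x$ to the velocity. The $1$-circles are the solutions of
$$\dot x=R\cos\theta,\qquad \dot\phi=R^{-1}\sin\theta,\qquad\dot\theta=1-R_x\sin\theta .$$
Thus $I=x-R\sin\theta$ is constant, and
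$$\dot x^2=\Theta-(x-I)^2,\qquad\ddot x=\tfrac12\Theta_x-(x-I),\qquad\dot\phi=(x-I)/\Theta .$$
Since $I$ lies between $H(c_+)$ and $H(c_-)$, we have $I=H(a)$ for some $a\in[-1,1]$. Suppose that $a\neq\pm1,\pm t$. By (\ref{factor}), $c$ then oscillates between the two simple roots of $E(\cdot,a)$, which lie in $(-1,1)$. The period is $L(a)=2\pi T_0[W^{-1/2}x'](a)$, and in one period $\phi$ increases by
$$\Delta\phi=2\int\frac{(x-I)\,dx}{\Theta\sqrt{\Theta-(x-I)^2}},$$
where the integral is taken between the turning points.

Now choose a contour surrounding $[-x_0,x_0]$, and put
$$\Psi(I)=\frac1{2\pi i}\oint\frac{(x-I)\,dx}{\Theta\sqrt{(x-I)^2-\Theta}},\qquad G(I)=\frac1{2\pi i}\oint\frac{dx}{((x-I)^2-\Theta)^{3/2}},$$
where the square root is positive for real $x>x_0$. These are analytic for $I\in[-1,1]$. Moreover, $d\Psi/dI=G$, and $G\circ H=\Phi(H)$ by (\ref{factor}). Shrinking the contour onto the cut and the two poles $\pm x_0$, we obtain
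$$\Psi(I)=\frac{\Delta\phi}{2\pi}+\frac\Lambda{4\pi}\big[\operatorname{sgn}(x_0+I)-\operatorname{sgn}(x_0-I)\big].$$
Since $\Theta$ is even, $\Psi(0)=0$. If $\Phi(H)=0$, it follows that $\Psi\equiv0$, and so $\Delta\phi\in\{0,\pm\Lambda\}$.

The curve therefore closes at time $L(a)$. By continuity, this remains true for the four excluded values of $a$. Finally, $g_H$ is close to $g_{\id}$, and $L$ is uniformly close to the length $2\pi t$ of the $1$-circles of $g_{\id}$. Each $1$-circle is therefore $C^1$ close to a round circle traversed once, and so is embedded.
\end{proof}

Let $u$ be an odd holomorphic function with $u(1)=0$. Then $\beta(\xi)=-u(\cos\xi)/\sin\xi$ has a Fourier series $\sum\beta_n\sin n\xi$ with $n=2,4,6,\dots$, and we define an even function $f_u$ by
\begin{equation}\label{diff}
f_u(\cos\xi)=\sin\omega\,\big[\beta(\xi+\omega)-\beta(\xi-\omega)\big]=2\sin\omega\sum\beta_n\sin n\omega\,\cos n\xi .
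\end{equation}
Notice that $\langle f_u\rangle=0$, where $\langle f\rangle$ denotes the average of $f(\cos\xi)$ over real $\xi$.

\begin{lem}\label{linear}
For each profile $H$, there are functions $w(c)=w(-c)$ and $b(c,a)=b(-c,-a)$ with $|w-1|_{\rho,6}+|b|_{\rho,6}\le C|H-\id|_{\rho,10}$, such that
\begin{equation}\label{lin}
D\Phi(H)(uH')=u\,\Phi(H)'+\tfrac32(H')^{-5/2}\big(T_2F+T_1[bF]\big),
\end{equation}
where $F=(t^2-c^2)\,w\,f_u$. When $H=\id$, the corresponding variation of $\Theta$ at fixed $x$ is $F/t$.
\end{lem}
\begin{proof}
Let a dot denote the variation at fixed $\xi$, and let $\delta\Theta$ denote the variation at fixed $x$, so that $x'\delta\Theta=x'\dot\Theta-\Theta'\dot x$. Differentiating $\Phi(H)=G\circ H$, first for real $a$ and then everywhere by analytic continuation, we get
$$D\Phi(H)(uH')=u\,\Phi(H)'+\tfrac32T_2\big[W^{-5/2}x'\delta\Theta\big].$$
Put $h(\xi)=H(\cos\xi)$, so that $\dot h=\beta h_\xi$, and let the subscripts $\pm$ indicate evaluation at $\xi\pm\omega$. Then $x=\frac12(h_++h_-)$ and $R=\frac12(h_--h_+)=d\sin\omega\sin\xi$. Hence
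$$x_\xi\dot\Theta-\Theta_\xi\dot x=2R\,(x_\xi\dot R-R_\xi\dot x)=R\,(h_\xi)_+(h_\xi)_-\,(\beta_--\beta_+).$$
Since $\sin(\xi+\omega)\sin(\xi-\omega)=t^2-c^2$, division by $-\sin\xi$ gives
$$x'\delta\Theta=(t^2-c^2)\,d\,H'(c_+)H'(c_-)\,f_u .$$

Now observe that $W(c,c_\pm)=d(c)H'(c_\pm)$. The function
$$\widetilde W(c,a)=\big(W(c,a)/d(c)H'(a)\big)^{-5/2}$$
therefore equals $1$ at $a=c_\pm$. Consequently $\widetilde W=1+Eb$, where $b$ is the second divided difference of $\widetilde W(c,\cdot)$ at $c_+$, $c_-$, and $a$. This divided difference is an average of $\frac12\partial_a^2\widetilde W$ over a triangle in $U_\rho$, so $b$ satisfies the stated bound. Setting $w=d^{-3/2}H'(c_+)H'(c_-)$ and using $T_2[EbF]=T_1[bF]$, we obtain (\ref{lin}).
\end{proof}

The point of (\ref{lin}) is that its leading term does not depend on $H$, and can be diagonalized. Let $P_l$ be the Legendre polynomials. For $l\geq2$, let $B_l$ be the combination of $P_{l-2}$, $P_l$, and $P_{l+2}$ with $B_l''=P_l$; its coefficients are $O(l^{-2})$. Gegenbauer's product formula \cite[\S18.17]{dlmf} says that the $m_j$-average in (\ref{mean}) multiplies $P_l^{(j)}$ by $P_l^{(j)}(t)/P_l^{(j)}(1)$. Hence
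\begin{equation}\label{eigen}
T_1F=\frac{P_l'(t)\,P_l'}{l(l+1)}\quad\text{if }F'=P_l,\ l\geq1,\qquad T_2B_l=\frac{P_l''(t)\,P_l''}{3(l-1)l(l+1)(l+2)},
\end{equation}
while $T_j$ annihilates polynomials of degree less than $2j$.

Because $P_4''=\frac{15}2(7c^2-1)$, the eigenvalue for $l=4$ vanishes at $\omega_0$. Let $\pp$ be the multiple of the functional $y\mapsto\int_{-1}^1y\,P_4''\,(1-a^2)^2da$ for which
$$\pp(1)=0,\qquad\pp(a^2)=1,\qquad\pp(a^4)=\tfrac6{11},\qquad\pp(a^6)=\tfrac{45}{143}.$$
By orthogonality, $\pp(P_l'')=0$ for $l\neq4$. Thus
\begin{equation}\label{four}
\pp(T_2F)=\lambda\,\qq(F),
\end{equation}
where $\qq(F)$ is the coefficient of $P_4$ in $F''$, and where $\lambda=\pp(T_2B_4)$ is a function of $\omega$ with a simple zero at $\omega_0$. We next check that this is the only resonance.

\begin{lem}\label{arith}
The number $\omega_0/\pi$ is irrational, and $P_l''(1/\sqrt7)\neq0$ for every even $l\geq2$ other than $4$.
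\end{lem}
\begin{proof}
The first claim holds because $2\cos2\omega_0=-10/7$ is not an algebraic integer. For the second, write $l=2m+2$. Then $P_l''(c)/P_l''(1)={}_2F_1(-m,m+\frac52;3;1-c^2)$. With $N_i=i(2i+5)$, the value of this at $c^2=1/7$ is
$$\sum_{j\geq0}\frac{2\cdot3^j}{7^j\,j!\,(j+2)!}\prod_{i<j}(N_i-N_m)=(7-N_m)\Big(\frac17+\sum_{j\geq2}r_j\Big),$$
where $r_j$ is an integer multiple of $3^j/(7^jj!(j+2)!)$. If $s(j)$ denotes the sum of the ternary digits of $j$, the latter number has $3$-adic valuation $\frac12(s(j)+s(j+2))-1$. This is positive for $j\geq2$, since $j$ and $j+2$ are then not both powers of $3$. The second factor is therefore a $3$-adic unit, and the first vanishes only for $m=1$.
\end{proof}

We can now construct an approximate solution by the usual recursion for bifurcation from a simple eigenvalue \cite{cr}. It will be essential that the rotation number moves to first order along the branch. Let
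$$\vartheta(c)=(c^2-\tfrac17)(c^4-2c^2+\tfrac58).$$

\begin{lem}\label{formal}
There are real odd polynomials $v_1,\dots,v_4$, vanishing at $1$, such that the profile $H_\epsilon=\id+\sum\epsilon^jv_j$ satisfies
$$|\Phi(H_\epsilon)|_{1,0}=O(\epsilon^5)\qquad\text{when }\ \omega=\omega_0+\epsilon .$$
At $\omega=\omega_0$, the polynomial $(t^2-c^2)f_{v_1}$ is a non-zero multiple of $\vartheta$.
\end{lem}
\begin{proof}
Write $\Phi(\id+u)=L_\omega u+Q_\omega(u,u)+\cdots$. By Lemma \ref{linear},
$$L_\omega u=\tfrac32T_2\big[(t^2-c^2)f_u\big].$$
Let $\mathcal P$ be the space of real odd polynomials vanishing at $1$, and take $\omega=\omega_0$. Since $\omega_0/\pi$ is irrational, $u\mapsto f_u$ maps $\mathcal P$ bijectively onto the even polynomials with $\langle f\rangle=0$. The products $(t^2-c^2)f_u$ therefore form a complement to the span of $1$ and $c^2$ among even polynomials. By (\ref{eigen}) and Lemma \ref{arith}, $L_{\omega_0}$ maps $\mathcal P$ onto the even polynomials annihilated by $\pp$, and has a one-dimensional kernel. Since $\langle c^4-2c^2+\frac58\rangle=0$ and $\vartheta''''=360(c^2-\frac17)$, the kernel is spanned by the element $v$ with $(t^2-c^2)f_v=t\vartheta$. Moreover $\qq(\vartheta)\neq0$, so $\pp(\partial_\omega L_\omega v)\neq0$ at $\omega_0$ by (\ref{four}).

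Substitute $u=\tau v+\sum_{j\geq2}\tau^ju_j$ and $\omega=\omega_0+\sum_{j\geq1}\tau^j\omega_j$ into $\Phi(\id+u)$, with $u_j\in\mathcal P$. The coefficient of $\tau^{j+1}$ is
$$L_{\omega_0}u_{j+1}+\omega_j\,\partial_\omega L_\omega v+y_j,$$
where $y_j$ is an even polynomial determined by the earlier terms, and $y_1=Q_{\omega_0}(v,v)$. We can thus choose $\omega_j$ and $u_{j+1}$ successively so that all these coefficients vanish. If $\omega_1\neq0$, we may then use $\epsilon=\omega-\omega_0$ as the formal parameter, and truncation proves the lemma. It therefore remains to show that $\pp(y_1)\neq0$.

Take $\omega=\omega_0$ and $H=\id+\tau v$. As a function of $x/t$, we then have $\Theta=\Theta_{\id}+\tau\vartheta+\tau^2\vartheta_2+\cdots$ for some even polynomial $\vartheta_2$. Since $T_2\vartheta=0$, expansion of the integral defining $G$ gives
$$G=t\,\tau^2\big(\tfrac32T_2\vartheta_2+\tfrac{15}8T_3[\vartheta^2]\big)+O(\tau^3),$$
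and $\Phi(H)=G\circ H$ has the same leading term. By (\ref{four}), $\pp(y_1)=\frac{15}8t\,\pp(T_3[\vartheta^2])$. Now $\vartheta^2=c^{12}-\frac{30}7c^{10}+\frac{1257}{196}c^8+\cdots$, so (\ref{mean}) yields
$$T_3[\vartheta^2]=924\,Z_6-900\,Z_4+\tfrac{1257}7\,Z_2+\text{const},$$
where $Z_n$ is the $m_3$-average of $(ta+\sigma\sqrt{(1-t^2)(1-a^2)})^n$. The moments of $m_3$ of orders $2$, $4$, $6$ are $\frac18$, $\frac3{80}$, $\frac1{64}$. Hence
$$Z_2=\frac{3+a^2}{28},\qquad Z_4=\frac{27+36a^2-43a^4}{980},\qquad Z_6=\frac{27+81a^2-153a^4+53a^6}{2744},$$
and therefore
$$\pp(T_3[\vartheta^2])=\frac{3051}{637}-\frac{6210}{539}+\frac{1257}{196}=-\frac{1275}{4004}\neq0 .\eqno\qedhere$$
\end{proof}

We next choose the rotation number. The bounds that we need fail for almost every $\omega$, so a measure estimate will not suffice. Instead we use a variant of Schmidt's game \cite{sch}, with a potential function as in \cite{fsu}.

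\begin{lem}\label{game}
For each $M\geq1$, there are arbitrarily small $\epsilon>0$ for which $\omega=\omega_0+\epsilon$ satisfies
\begin{equation}\label{dio}
|\sin n\omega|\geq\frac\epsilon n\quad(n\geq1),\qquad|P_l''(\cos\omega)|\geq M\epsilon\,l^{1/2}\quad(l\geq2\text{ even},\ l\neq4).
\end{equation}
\end{lem}
\begin{proof}
Let $l$ be even and $\nu=l+\frac12$. The function $z(\omega)=(\sin\omega)^{5/2}P_l''(\cos\omega)$ satisfies
$$z''+\Big(\nu^2-\frac{15}{4\sin^2\omega}\Big)z=0,\qquad z'(\tfrac\pi2)=0,\qquad|z(\tfrac\pi2)|=l(l+1)|P_l(0)|\geq\frac{l^{3/2}}C .$$
Variation of constants shows that, on $[\frac\pi4,\frac\pi2]$,
$$\frac{z(\omega)}{z(\frac\pi2)}=\cos\nu(\tfrac\pi2-\omega)+O(l^{-1}),\qquad\frac{z'(\omega)}{\nu z(\frac\pi2)}=\sin\nu(\tfrac\pi2-\omega)+O(l^{-1}).$$
So for large $l$, the zeros of $z$ near $\omega_0$ lie within $O(l^{-2})$ of distinct points of the form $\pi p/N$, where $N=4l+2$ and $p\in\ZZ$. Moreover, $|z(\omega)|$ is at least $l^{5/2}/C$ times the distance from $\omega$ to these zeros.

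Let $\delta$ be small, and let $J_0=[\omega_0+\delta,\omega_0+2\delta]$. For a given $N_0$, the conditions (\ref{dio}) with $n\le N_0$ or $4l+2\le N_0$ hold throughout $J_0$ once $\delta$ is small enough, by Lemma \ref{arith}. To each pair $(p,N)$ with $N>N_0$, attach one {\em forbidden interval} centered at $\pi p/N$, and another centered at the corresponding zero, if there is one. Give both of them length $M'\delta/N^2$. If $M'$ is a large multiple of $M$, any point of $J_0$ outside all the forbidden intervals satisfies (\ref{dio}). For small $\delta$, these intervals lie within $C/N^2$ of $\pi p/N$.

Let $\delta_i=216^{-i}\delta$. If $q$ is the denominator of $p/N$ in lowest terms, define the {\em level} of the intervals attached to $(p,N)$ to be the least $i\geq0$ with $q^2\delta_i\le1$. We will construct nested closed intervals $J_i$ of length $\delta_i$ such that
$$V_i:=\sum\big(|\mathcal I|/\delta_i\big)^{2/3}\le\tfrac1{36},$$
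where the sum runs over the forbidden intervals $\mathcal I$ of level at most $i$ which meet $J_i$. The common point of the $J_i$ then lies in no forbidden interval, since otherwise $V_i\to\infty$.

Fix $N$. The points $\pi p/N$ which contribute to $V_0$ lie in an interval of length $C(\delta+N^{-2})$, and are separated by at least $\max(\delta,1/N)$. Their number is therefore bounded. Hence $V_0\le C\sum_{N>N_0}(M'/N^2)^{2/3}$, which is at most $\frac1{36}$ if $N_0$ is chosen large in terms of $M'$.

Given $J_i$, divide it into $216$ equal parts. Each interval counted in $V_i$ has length at most $\delta_{i+1}$, and so meets at most three of the parts. For at least one part $J_{i+1}$, the intervals of level at most $i$ therefore contribute no more than $\frac3{216}\cdot36\,V_i\le\frac1{72}$ to $V_{i+1}$. The reduced fractions of level $i+1$ satisfy $\delta_{i+1}\le q^{-2}<216\,\delta_{i+1}$, and are separated by at least $\delta_{i+1}$. So only boundedly many of them can contribute to $V_{i+1}$. Summing over $N=mq$, each contributes at most $2\sum_m(216M'\delta/m^2)^{2/3}$. For small $\delta$ the total is less than $\frac1{72}$, and the induction is complete.
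\end{proof}

These choices allow us to invert the operator appearing in (\ref{lin}), uniformly over a neighborhood of $H_\epsilon$.

\begin{prop}\label{inverse}
There is an $M$ with the following property. Suppose that $\epsilon>0$ is sufficiently small, that $\omega=\omega_0+\epsilon$ satisfies (\ref{dio}), and that $H$ is a profile with $|H-H_\epsilon|_{\rho,10}\le\epsilon^2$. Then for each real even $y$ with $|y|_{\rho,3}<\infty$, there is a real even $f$ with
$$\langle f\rangle=0,\qquad|f|_{\rho,0}\le C\epsilon^{-1}|y|_{\rho,3},$$
such that $F=(t^2-c^2)wf$ solves $T_2F+T_1[bF]=y$.
\end{prop}
\begin{proof}
For $Y=\sum Y_lP_l$, put $\|Y\|_s=\sum|Y_l|(1+l)^se^{\rho l}$. We record three elementary facts about these norms.

(a) Laplace's integral gives $|P_l|\le e^{\rho l}$ on $U_\rho$, so $|Y|_{\rho,0}\le\|Y\|_0$. Conversely, the Chebyshev coefficients of $Y$ are at most $C(1+n)^{-3}e^{-\rho n}|Y|_{\rho,3}$. The coefficient of $P_l$ in the $n$th Chebyshev polynomial is at most $2l+1$ in size, and vanishes for $l>n$. Thus $|Y_l|\le C(1+l)^{-2}e^{-\rho l}|Y|_{\rho,3}$, and $\|Y\|_0\le C|Y|_{\rho,3}$. The same estimate in each variable shows that $b=\sum b_{ij}P_i(c)P_j(a)$, with
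$$|b_{ij}|\le C\epsilon\,(1+i)^{-2}(1+j)^{-2}e^{-\rho(i+j)} .$$

(b) The product $P_jP_l$ is a convex combination of the $P_k$ with $|l-j|\le k\le l+j$ \cite[\S18.18]{dlmf}. Hence $\|P_jY\|_s\le(1+j)^{|s|}e^{\rho j}\|Y\|_s$.

(c) We have $(2l+1)P_l=P_{l+1}'-P_{l-1}'$, and $P_l'$ is the sum of $(2j+1)P_j$ over all $j<l$ with $l-j$ odd. For each fixed $s$, differentiation is therefore bounded from $\|\cdot\|_s$ to $\|\cdot\|_{s-1}$, and integration is bounded in the opposite direction.

Since $|P_l'(t)|\le Cl^{1/2}$ \cite[Theorem 8.21.8]{sze}, it follows from (\ref{eigen}) and (c) that $\|T_1F\|_{-1/2}\le C\|F\|_0$. By (a) and (b), we then also have
\begin{equation}\label{small}
\|T_1[bF]\|_{-1/2}\le C\epsilon\,\|F\|_0 .
\end{equation}
Next, any even $y$ can be written as $\sum y_lP_l''$, with $l\geq2$ even, and (c) shows that $\sum|y_l|\,l^{3/2}e^{\rho l}\le C\|y\|_{-1/2}$. By (\ref{eigen}), a right inverse of $T_2$ is given by
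$$Sy=\frac{\pp(y)}\lambda B_4+S'y,\qquad S'y=\sum_{l\neq4}\frac{3(l-1)l(l+1)(l+2)}{P_l''(t)}\,y_lB_l .$$
Here $|\lambda|$ is comparable to $\epsilon$. Since $\|B_l\|_0\le Cl^{-2}e^{\rho l}$, condition (\ref{dio}) gives
\begin{equation}\label{big}
\|S'y\|_0\le\frac C{M\epsilon}\,\|y\|_{-1/2}.
\end{equation}

For even $Y$, let $\Pi Y=Y-Y(t)+\alpha(t^2-c^2)$, where the constant $\alpha$ is chosen so that $f=\Pi Y/((t^2-c^2)w)$ satisfies $\langle f\rangle=0$. Cauchy's estimates on $[-1,1]$ and the maximum principle show that $\|\Pi Y\|_0+|f|_{\rho,0}\le C\|Y\|_0$. The operator $\Pi$ annihilates $1$ and $c^2$, fixes every function of the form $(t^2-c^2)wf_u$, and satisfies $T_2\Pi=T_2$. It is therefore enough to solve $Y+ST_1[b\,\Pi Y]=Sy$ with $\|Y\|_0\le C\epsilon^{-1}\|y\|_{-1/2}$. This equation reads
\begin{equation}\label{fred}
Y+\mu(Y)B_4+S'T_1[b\,\Pi Y]=Sy,\qquad\mu(Y)=\lambda^{-1}\pp(T_1[b\,\Pi Y]).
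\end{equation}
By (\ref{small}) and (\ref{big}), the functional $\mu$ has norm at most $C$, and the operator $S'T_1b\Pi$ has norm at most $C/M$. We claim that
\begin{equation}\label{claim}
1+\mu(B_4)=-1+O(\epsilon).
\end{equation}
Granting this, $Y\mapsto Y+\mu(Y)B_4$ has an inverse of norm at most $C$. If $M$ is large, a Neumann series then solves (\ref{fred}), with the required bound.

To prove (\ref{claim}), we evaluate (\ref{lin}) at $u=v_1$ in two ways. By Lemma \ref{formal}, the function $F_1=(t^2-c^2)wf_{v_1}$ differs from $\kappa B_4$ by an even quadratic polynomial and a term of norm $O(\epsilon)$, where $\kappa\neq0$ is a constant. Hence $F_1=\Pi F_1=\kappa\,\Pi B_4+O(\epsilon)$, and (\ref{four}) and (\ref{small}) give
\begin{equation}\label{first}
\pp\big(T_2F_1+T_1[bF_1]\big)=\lambda\kappa\,(1+\mu(B_4))+O(\epsilon^2).
\end{equation}
On the other hand, $H=\id+\epsilon v_1+O(\epsilon^2)$ and $L_\omega v_1=O(\epsilon)$. Thus $\Phi(H)=O(\epsilon^2)$, and
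$$D\Phi(H)(v_1H')=L_\omega(v_1H')+2\epsilon\,Q_\omega(v_1,v_1)+O(\epsilon^2)=O(\epsilon).$$
By (\ref{four}), the functional $\pp\circ L_\omega$ has norm $O(\epsilon)$ on odd functions vanishing at $1$. So $\pp(L_\omega(v_1H'))=\pp(L_\omega v_1)+O(\epsilon^2)$. For the same reason, Lemma \ref{formal} implies that $\pp(L_\omega v_1)+\epsilon\,\pp(Q_\omega(v_1,v_1))=O(\epsilon^2)$. Consequently,
$$\pp\big(D\Phi(H)(v_1H')\big)=-\pp(L_\omega v_1)+O(\epsilon^2)=-\tfrac32\lambda\kappa+O(\epsilon^2).$$
Since $H'=1+O(\epsilon)$, equation (\ref{lin}) now shows that the left side of (\ref{first}) equals $-\lambda\kappa+O(\epsilon^2)$. This proves (\ref{claim}).
\end{proof}

We can now answer Bryant's question.

\begin{thm}\label{main}
There is a sequence of real-analytic metrics on $S^2$, none of which has constant Gauss curvature, such that every $1$-circle of each metric is a simple closed curve. These metrics are rotationally symmetric, and converge smoothly to the round metric of curvature $6$. In particular, they may be taken to have positive curvature.
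\end{thm}
\begin{proof}
Take $M$ as in Proposition \ref{inverse}, and take a small $\epsilon$ as in Lemma \ref{game}. Put $\rho_j=\frac12+2^{-j-1}$ and $\delta_j=2^{-j-3}$, so that $\rho_{j+1}=\rho_j-2\delta_j$. Beginning with $H^0=H_\epsilon$, we will construct profiles $H^j$ on $U_{\rho_j}$ with $|H^j-H_\epsilon|_{\rho_j,10}\le\epsilon^2$. Let $e_j=|\Phi(H^j)|_{\rho_j,0}$, so that $e_0=O(\epsilon^5)$.

Given $H=H^j$, apply Proposition \ref{inverse} on $U_{\rho_j-\delta_j}$ to $y=-\frac23(H')^{5/2}\Phi(H)$. By Cauchy's estimates, the resulting function $f$ is bounded there by $C\epsilon^{-1}\delta_j^{-3}e_j$. Since $f$ is even and $\langle f\rangle=0$, we can solve $f_u=f$ term by term in (\ref{diff}). The first condition of (\ref{dio}) gives $|u|_{\rho_{j+1},10}\le C\epsilon^{-2}\delta_j^{-15}e_j$. Set $H^{j+1}=H+uH'$. Then
$$|H^{j+1}-H^j|_{\rho_{j+1},10}\le C\epsilon^{-2}\delta_j^{-16}e_j .$$
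By (\ref{lin}), $\Phi(H)+D\Phi(H)(uH')=u\,\Phi(H)'$. Taylor's theorem therefore yields
$$e_{j+1}\le C_1\,\epsilon^{-4}\,2^{32j}e_j^2$$
for some constant $C_1\geq1$. The numbers $\eta_j=C_1\epsilon^{-4}2^{32(j+1)}e_j$ thus satisfy $\eta_{j+1}\le\eta_j^2$ and $\eta_0=O(\epsilon)$. The sum of all the corrections is at most $C\epsilon^2\sum\eta_j=O(\epsilon^3)$. For small $\epsilon$ the iteration therefore never leaves the allowed neighborhood of $H_\epsilon$, and it converges on $U_{1/2}$ to a profile
$$H=\id+\epsilon v_1+O(\epsilon^2)\qquad\text{with}\qquad\Phi(H)=0 .$$

By Lemma \ref{closing}, every $1$-circle of $g_H$ is simple and closed. By Lemmas \ref{linear} and \ref{formal}, $\Theta$ differs near $x=0$ from a quadratic polynomial in $x$ by $\kappa'\epsilon\,\vartheta(x/t)+O(\epsilon^2)$, for a constant $\kappa'\neq0$. Since $\vartheta''''(0)\neq0$, the curvature $-\frac12\Theta_{xx}$ is not constant. Finally, as $\epsilon\to0$, the metrics converge to the round metric of curvature $\tan^2\omega_0=6$.
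\end{proof}

Rescaling gives counterexamples for every $k\neq0$. In these examples, however, the circles do not all have the same length, as our second result shows. Its proof follows the pattern of Green's theorem \cite{green}: an inequality along each curve is played against a global volume identity, of the kind introduced by Weinstein \cite{wein}.

\begin{thm}\label{rigid}
Let $g$ be a smooth metric on $S^2$ whose $k$-circles are all simple closed curves of the same length, for some $k\in\RR$. If $k=0$, suppose also that each of these curves bisects the area. Then $g$ has constant curvature.
\end{thm}
\begin{proof}
Let $\mathcal A$ be the area and $L$ the common length. The unit tangent bundle $\Sigma\approx\RP^3$ carries the usual coframe, with
$$d\theta^1=\theta^0\wedge\theta^2,\qquad d\theta^2=-\theta^0\wedge\theta^1,\qquad d\theta^0=-K\,\theta^1\wedge\theta^2 .$$
Put $\psi=\theta^0-k\theta^1$ and $\kappa=K+k^2$. The $k$-circles are the orbits of the vector field $X$ with $\theta^1(X)=1$ and $\theta^2(X)=\psi(X)=0$, and
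\begin{equation}\label{lie}
\mathcal L_X\theta^1=k\theta^2,\qquad\mathcal L_X\theta^2=\psi,\qquad\mathcal L_X\psi=-\kappa\,\theta^2 .
\end{equation}
The flow is a free circle action of period $L$. The closed form $\Omega=\psi\wedge\theta^2=d\theta^1-k\,\theta^1\wedge\theta^2$ descends to an area form on the quotient $N$. Hence $N\approx S^2$, and $\Sigma\to N$ has Euler number $\pm2$.

By (\ref{lie}), the tangent vectors to $N$ at an orbit correspond to the solutions of $J''+\kappa J=0$ along it, where $J$ is the normal displacement. All of these solutions are therefore periodic. Up to sign, the first variations of length and of enclosed area are $k\int J$ and $\int J$. Our hypotheses thus imply that
\begin{equation}\label{bal}
\int_0^LJ\,ds=0
\end{equation}
for every solution. Let $V=(J_1,J_2)$ be a pair of solutions with $\det(V,V')=1$. Projecting the vertical direction of $\Sigma$ to $N$ defines a covering map from $\Sigma$ to the unit tangent bundle of $N$, whose degree is the winding number of $V$; this observation comes from \cite{lm1}. Both spaces have fundamental group $\ZZ_2$, so the winding number is one.

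By (\ref{bal}), a primitive $\Gamma$ of $V$ is therefore a closed, strictly convex plane curve. It is parameterized by affine arclength, and has affine curvature $\kappa$. The solutions of $z''+\kappa z=1$ are exactly the functions $\det(\Gamma,V)$, for the various choices of primitive, and the integral of any such solution is twice the area enclosed by $\Gamma$. Blaschke's affine isoperimetric inequality \cite{bla} states that $L^3$ is at most $8\pi^2$ times this area, with equality only for ellipses. Thus
\begin{equation}\label{affine}
z''+\kappa z=1\quad\Longrightarrow\quad\frac1L\int_0^Lz\,ds\geq\frac{L^2}{4\pi^2},
\end{equation}
with equality only if $\kappa$ is constant along the orbit.

Now choose a $1$-form $\eta$ on $\Sigma$ with $d\eta=\theta^1\wedge\theta^2$. By (\ref{bal}), its integral is the same over every orbit. After adding an exact form, we may therefore assume that $\eta(X)$ is a constant $\gamma$, so that $\mathcal L_X\eta=\theta^2$. Write $\eta=\gamma\theta^1+p\,\theta^2+r\psi$. Then (\ref{lie}) gives $p=-Xr$ and
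$$X^2r+\kappa r=-e,\qquad e:=1-k\gamma .$$
The invariant form $\alpha=\theta^1-k\eta$ satisfies $\alpha(X)=e$ and $d\alpha=\Omega$. Since $\Omega$ is not exact on $N$, we have $e\neq0$, and the Euler number shows that $|\int_N\Omega|=2|e|L$. The volume of $\Sigma$ is therefore $2\pi\mathcal A=2|e|L^2$.

By Gauss--Bonnet, $d(\eta+\frac{\mathcal A}{4\pi}\theta^0)$ is the pull-back of an exact form on $S^2$. Since $H^1(\Sigma;\RR)=0$, the form $\eta+\frac{\mathcal A}{4\pi}\theta^0$ integrates to zero over each fiber of $\Sigma\to S^2$. Hence $r$ has mean value $-\mathcal A/4\pi$. The function $z=-r/e$ thus solves $z''+\kappa z=1$ along every orbit, and its mean over $\Sigma$ is $\mathcal A/4\pi e=\pm L^2/4\pi^2$. Equality must therefore hold in (\ref{affine}) on every orbit. So $XK=0$, and since the orbits leave each point of $S^2$ in every direction, $K$ is constant.
\end{proof}

Together, Theorems \ref{main} and \ref{rigid} show that the condition of equal lengths plays quite different roles for geodesics and for other circles. For $k=0$ it follows from simplicity and closedness, and it still leaves an infinite-dimensional family of metrics. For $k\neq0$ it is exactly what separates flexibility from rigidity on $S^2$. There is no conflict between Theorem \ref{main} and the local rigidity theorem of \cite{jm}. When our examples are rescaled to have area $4\pi$, the geodesic curvature of their circles tends to the exceptional value $1/\sqrt6$, at which the linearized operator has a kernel.

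Several questions remain. We do not know whether there are counterexamples without a Killing field, or on surfaces of higher genus. Nor do we settle the question, raised at the end of \cite{lm2}, of whether the space of Zoll metrics on $S^2$ is connected. Theorem \ref{rigid} does show that the areas of the hemispheres cut out by the geodesics distinguish the round metric from every other Zoll metric, and it would be interesting to know whether they can be used to deform an arbitrary Zoll metric to the round one.

\end{document}
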